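\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\T}{T}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\D}{D}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cEnd}{\mathcal{E}nd\,}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Bogomolov--Gieseker type inequalities in positive characteristic]{Bogomolov--Gieseker type inequalities on all smooth threefolds in positive characteristic}
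\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Tilt-stability, Bogomolov--Gieseker inequality, positive characteristic, Frobenius morphism, Reider type theorem}

\begin{abstract}
We bound the third Chern character of tilt-semistable objects on every smooth projective threefold in positive characteristic. The bound is the one conjectured by Bayer, Macr\`i and Toda, plus an explicit correction which is asymptotically optimal. If the cotangent bundle has no subsheaf of positive slope, the correction vanishes beyond an explicit threshold. This threshold is bounded by an absolute constant when the canonical class is numerically trivial, and it is zero in the case treated by H.~M.~Sun. We also show by an example that the uncorrected inequality can fail on a threefold with vanishing Chern classes.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{S1}

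Let $X$ be a smooth projective threefold, $H$ an ample divisor and $B$ a $\mathbb{Q}$-divisor on $X$. Write $\ch^\beta=e^{-B-\beta H}\ch$. In order to construct Bridgeland stability conditions, Bayer, Macr\`i and Toda \cite{BMT} conjectured that a $\nu_{\alpha,\beta}$-semistable object $E$ with $\nu_{\alpha,\beta}(E)=0$ satisfies
\begin{equation}\label{BMT}
\ch_3^\beta(E)\leq\frac{\alpha^2}{6}H^2\ch_1^\beta(E).
\end{equation}
Stability conditions are now known to exist by another method \cite{Li,LLL}, but inequalities such as (\ref{BMT}) are still what is needed in many geometric applications.

In characteristic zero, (\ref{BMT}) is true on $\PP^3$ \cite{Mac} and on abelian threefolds \cite{BMS}. It is false in general, even on Calabi--Yau threefolds \cite{Sch,MaS}, and a version with a correction term was proposed in \cite{BMSZ}. Cheng and Feyzbakhsh \cite{CF} obtained an inequality with a larger leading coefficient. Inequalities for large $\alpha$ on complex threefolds are given in \cite{Rek,OAI}. Li, Liu, Perry and Zhao \cite{LLPZ} proved the corrected conjecture on all smooth projective varieties of characteristic zero.

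Much less is known in characteristic $p>0$, where the corrected conjecture was formulated by Liu and Mao \cite[Conjecture 1.4]{LM}. Hao Max Sun \cite[Theorem 1.1]{Sun} proved (\ref{BMT}) for $B=0$ under three hypotheses: $K_X\sim_{num}0$, $Hc_2(X)=0$, and $T_X$ is $\mu_H$-semistable. In this paper we remove all three.

Our result involves two invariants. Put
$$\Delta=(H^2\ch_1^\beta)^2-2(H^3\ch_0)(H\ch_2^\beta),$$
which does not depend on $\beta$. Let $\delta\geq0$ be the least number such that
$$\Delta(G)+\delta^2(H^3\rk G)^2\geq0$$
for all $\mu_H$-semistable sheaves $G$. It measures the failure of Bogomolov's inequality and is finite by \cite{Kos}. Tilt-stability is defined for $\alpha>\delta$.

Next, for a coherent sheaf $V$, let $b(V)$ be the least integer $b\geq0$ for which there is an exact sequence $\cL_1\to\cL_0\to V\to0$, where $\cL_0$ and $\cL_1$ are finite direct sums of line bundles $\cO_X(jH)$ with $j\geq-b$. If $F$ is the Frobenius morphism, then $b(F^*V)\leq p\,b(V)$. So we may define
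$$\lambda=\lim_{n\to\infty}\frac{b(F^{n*}T_X)}{p^n}\leq b(T_X).$$

\begin{theorem}\label{main}
Let $X$ be any smooth projective threefold over an algebraically closed field of characteristic $p>0$, with $H$ and $B$ as above. Then $\delta\leq3\lambda$. Let $\alpha>\delta$, and let $E$ be a $\nu_{\alpha,\beta}$-semistable object with $\nu_{\alpha,\beta}(E)=0$.
\begin{enumerate}
\item We have
$$\ch_3^\beta(E)\leq\Big(\frac{\alpha^2}{6}+\frac{\delta^2}{3}+\frac{9000\lambda^3}{\sqrt{\alpha^2-\delta^2}}\Big)H^2\ch_1^\beta(E).$$
\item If $\mu_H^+(\Omega_X^1)\leq0$, then $\delta=0$ and
$$\ch_3^\beta(E)\leq\frac{\alpha^2}{6}H^2\ch_1^\beta(E)+\frac{\max\{0,(57\lambda)^2-\alpha^2\}}{6}\sqrt{\Delta(E)}.$$
In particular, (\ref{BMT}) holds whenever $\alpha\geq57\lambda$.
\end{enumerate}
\end{theorem}

The invariant $\lambda$ has a numerical bound which does not involve $p$.

\begin{theorem}\label{lambda}
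Let $X$ and $H$ be as in Theorem \ref{main}.
\begin{enumerate}
\item If $K_X\sim_{num}0$, $Hc_2(X)=0$ and $T_X$ is $\mu_H$-semistable, then $\lambda=0$.
\item If $\kappa\geq0$ and $\kappa H-K_X$ is nef, then $\lambda\leq\max\{100\kappa,10^{13}\}$.
\end{enumerate}
\end{theorem}

Thus Theorem \ref{main} contains Sun's theorem in positive characteristic, and extends it to every $B$. The next result shows that the term $\delta^2/3$ is optimal. It also shows that the hypothesis on the tangent bundle cannot be deleted from Sun's theorem or from Theorem \ref{main}(2).

\begin{theorem}\label{sharp}
\begin{enumerate}
\item Let $0\leq\gamma<\delta^2/3$. For every sufficiently large $\alpha$ there are $\beta$ and a $\nu_{\alpha,\beta}$-semistable sheaf $G$ with $\nu_{\alpha,\beta}(G)=0$ and
$$\ch_3^\beta(G)>\Big(\frac{\alpha^2}{6}+\gamma\Big)H^2\ch_1^\beta(G).$$
\item In characteristic $2$ there is a smooth polarized threefold $(X,H)$, all of whose Chern classes are numerically trivial, such that $\delta>0$ for $B=0$. On this threefold (\ref{BMT}) fails for every sufficiently large $\alpha$.
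\end{enumerate}
\end{theorem}

Here is an outline of the proof of Theorem \ref{main}. As in \cite{Sun}, we fix $p$ and pull $E$ back by $F^n$ with $n\to\infty$. Two ideas also appear in \cite{LLPZ}, the closest earlier work. One is to control the Harder--Narasimhan factors of a Frobenius pullback by the canonical filtration of Xiaotao Sun \cite{SunX}, and to apply a weak inequality to each factor. The other is to propagate an inequality from one value of $\alpha$ to all others. In \cite{LLPZ} the prime tends to infinity. For a fixed prime, Frobenius may destabilize sheaves by an amount which does not become negligible. We deal with this by pushing $F^{n*}E$ forward along a finite map to $\PP^3$. Using the two adjoints of the resulting functor, we bound the Harder--Narasimhan slopes on $\PP^3$ in terms of $\lambda$ alone (Proposition \ref{stab}). The only input on $\ch_3$ is then an elementary estimate on $\PP^3$. We have not tried to optimize the numerical constants.

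\subsection*{Applications}
We keep the notation of Theorem \ref{main}. The first two corollaries are immediate; for the first, note that $\sqrt{\Delta(E)}\leq H^2\ch_1^\beta(E)$ in Theorem \ref{main}(2).

\begin{corollary}\label{Gamma}
For every $\epsilon>\delta$ there is a constant $\gamma$ such that
$$\ch_3^\beta(E)\leq\Big(\frac{\alpha^2}{6}+\gamma\Big)H^2\ch_1^\beta(E)$$
for all $\alpha>\epsilon$ and all $\nu_{\alpha,\beta}$-semistable $E$ with $\nu_{\alpha,\beta}(E)=0$. If $\mu_H^+(\Omega^1_X)\leq0$, this also holds for $\epsilon=0$.
\end{corollary}

This is the inequality conjectured by Liu and Mao, written for objects of slope zero, with $\Gamma=\gamma H^2$ and $\mathsf{D}=\epsilon^2/2$ in their notation. The endpoint $\epsilon=\delta$ is not settled here when $\mu_H^+(\Omega^1_X)>0$.

\begin{corollary}\label{CY}
If $K_X\sim_{num}0$ and $T_X$ is $\mu_H$-semistable, then (\ref{BMT}) holds for all $\alpha\geq10^{15}$, whatever $X$, $H$, $B$ and $p$ are.
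\end{corollary}

By Langer \cite{Lan2}, the semistability is automatic here if $X$ is not uniruled. Finally we obtain a Reider type theorem on arbitrary threefolds. It is used in the proof of Theorem \ref{lambda}(2).

\begin{corollary}\label{Reider}
Let $m>300\lambda$ be an integer. Then $H^1(X,I_Z(K_X+mH))=0$ for every finite subscheme $Z\subset X$, possibly empty, of length less than $m/8$.
\end{corollary}

\subsection*{Organization of the paper}
Section \ref{S2} collects the facts on tilt-stability that we need. Section \ref{S3} compares stability on $X$ and on $\PP^3$. Theorem \ref{main} is proved in Section \ref{S4}, Corollary \ref{Reider} and Theorem \ref{lambda} in Section \ref{S5}, and Theorem \ref{sharp} in Section \ref{S6}.

\subsection*{Notation}
The ground field is algebraically closed of characteristic $p>0$, and $F\colon X\to X$ is the absolute Frobenius morphism. The cohomology sheaves of $E\in\D^b(X)$ are denoted by $\cH^j(E)$. We put
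$$v_i^\beta(E)=H^{3-i}\ch_i^\beta(E),\qquad v_i=v_i^0.$$

\section{Preliminaries}\label{S2}

\subsection{Stability for sheaves}
We use the slope $\mu=v_1/v_0$, with $\mu=+\infty$ on torsion sheaves. It differs by a constant from $\mu_H$, which is the case $B=0$. The largest and smallest Harder--Narasimhan (HN) slopes are denoted by $\mu^+$ and $\mu^-$. A sheaf is \emph{strongly semistable} if all its Frobenius pullbacks are semistable. Torsion free sheaves of rank one are examples.

A strongly semistable sheaf satisfies $\Delta\geq0$, by \cite[Theorem 3.2]{Lan1} and the Hodge index theorem. If $\mu_H^+(\Omega_X^1)\leq0$, then every semistable sheaf is strongly semistable \cite[Theorem 2.1]{MR}, so $\delta=0$. This applies in particular to $\PP^3$.

\subsection{Tilt-stability}
For $\beta\in\mathbb{R}$, the subcategories
\begin{align*}
\D_\beta^{\leq0}&=\{E\in\D^{\leq0}(X):\mu^-(\cH^0(E))>\beta\},\\
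\D_\beta^{\geq0}&=\{E\in\D^{\geq-1}(X):\mu^+(\cH^{-1}(E))\leq\beta\}
\end{align*}
form a bounded t-structure on $\D^b(X)$. Here and below, a slope condition on the zero sheaf is vacuous. We write $\Coh^\beta(X)$ for the heart and $\cH^0_\beta$ for the cohomology functor. On the heart we set
$$\nu_{\alpha,\beta}=\frac{v_2^\beta-\frac{\alpha^2}{2}v_0}{v_1^\beta},$$
with value $+\infty$ if $v_1^\beta=0$. An object $E$ is $\nu_{\alpha,\beta}$-semistable if $\nu_{\alpha,\beta}(E')\leq\nu_{\alpha,\beta}(E/E')$ for all subobjects $0\neq E'\subsetneq E$. We say that $E$ is \emph{balanced} at $(\alpha,\beta)$ if in addition $\nu_{\alpha,\beta}(E)=0$.

\begin{proposition}\label{Wall}
The following hold in the region $\alpha>\delta$.
\begin{enumerate}
\item HN filtrations for $\nu_{\alpha,\beta}$ exist, and semistable objects satisfy $\Delta+\delta^2v_0^2\geq0$.
\item A $\nu_{\alpha,\beta}$-semistable object of finite slope $\nu$ is balanced at $(\sqrt{\alpha^2+\nu^2},\beta+\nu)$.
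\item Semistability of an object $E$ changes only across a locally finite set of disjoint walls. Where $v_1^\beta(E)>0$, the walls are semicircles and semistability is a closed condition. If $E$ is semistable on such a wall and unstable in an adjacent chamber, then there is an exact sequence $0\to E'\to E\to E''\to0$ of objects which are semistable of the same slope on the wall, with $\nu_{\alpha,\beta}(E')>\nu_{\alpha,\beta}(E)$ on the side of that chamber.
\item A torsion free $\mu$-stable sheaf with $\mu>\beta$ is $\nu_{\alpha,\beta}$-semistable for $\alpha\gg0$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\delta=0$ see \cite[Sections 2--4 and Appendix B]{BMS}. In general one replaces $\ch$ by $(1-\frac{\epsilon^2}{2}H^2)\ch$ for rational $\epsilon$ decreasing to $\delta$, which restores Bogomolov's inequality. This theory is developed over any field in \cite[Section 9]{LM}; see also \cite[Section 2.2]{LLPZ}.
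\end{proof}

From now on we write $a=\sqrt{\alpha^2-\delta^2}$.

\begin{lemma}\label{gap}
Let $E$ be $\nu_{\alpha,\beta}$-semistable. If $\nu_{\alpha,\beta}(E)\geq0$, then $\mu^-(\cH^0(E))\geq\beta+a$. If $\nu_{\alpha,\beta}(E)\leq0$, then $\mu^+(\cH^{-1}(E))\leq\beta-a$. In either statement $a$ may be replaced by $\alpha$ if the torsion free HN factors of the sheaf in question are strongly semistable.
\end{lemma}

\begin{proof}
In the first case let $G$ be the last HN factor of $\cH^0(E)$. It is a quotient of $E$, and we may assume $\rk G>0$. In the second case let $G$ be the first HN factor of $\cH^{-1}(E)$, so that $G[1]\subset E$. In both cases
$$0\leq\frac{2v_2^\beta(G)}{v_0(G)}-\alpha^2=(\mu(G)-\beta)^2-\frac{\Delta(G)}{v_0(G)^2}-\alpha^2,$$
and the claims follow.
\end{proof}

In particular, a balanced object satisfies
\begin{equation}\label{rank}
v_1^\beta(E)\geq aH^3\big(\rk\cH^0(E)+\rk\cH^{-1}(E)\big).
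\end{equation}

\subsection{Bogomolov--Gieseker type inequalities}
For $E$ balanced at $(\alpha,\beta)$ we put
$$f=v_3^\beta-\frac{\alpha^2}{6}v_1^\beta,\qquad \tilde f=f-\frac{\delta^2}{3}v_1^\beta,\qquad M=\frac{v_1^\beta}{a},\qquad h=\frac{\Delta+\delta^2v_0^2}{M}.$$
Since $\Delta+\delta^2v_0^2=a^2(M^2-v_0^2)$, we have $M\geq|v_0|$. For fixed $a$, the functions $h$ and $\sqrt{\Delta+\delta^2v_0^2}$ are concave and homogeneous of degree one in $(M,v_0)$, hence superadditive. The following lemma is a variant of the reductions in \cite[Section 5]{BMS} and \cite[Section 2.3]{LLPZ}.

\begin{lemma}\label{prop}
Let $a_0>0$ and $C\geq0$.
\begin{enumerate}
\item If $\tilde f\leq a_0^3M/3$ for all balanced objects with $a=a_0$, then the same inequality holds for all balanced objects.
\item Assume that $\delta=0$ and that $f\leq Ch$ for all balanced objects with $a=a_0$. Put $a_1=a_0+3C$. Then $f\leq\frac16\max\{0,a_1^2-\alpha^2\}\sqrt{\Delta}$ for all balanced objects.
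\end{enumerate}
\end{lemma}

\begin{proof}
For a balanced object $E$, parametrize the curve $\{\nu_{\alpha,\beta}(E)=0,\ v_1^\beta(E)>0\}$ by $a>0$. Along it $v_2^\beta=\alpha^2v_0/2$ and $d\beta/da=-v_0/M$. Since $\partial v_i^\beta/\partial\beta=-v_{i-1}^\beta$, we get
\begin{equation}\label{der}
\frac{d\tilde f}{da}=-\frac h3,\qquad\frac{dM}{da}=-\frac{h}{a^3}.
\end{equation}
In particular $h$ is non-decreasing in $a$.

Let $J\subset\mathbb{R}_{>0}$ be a compact interval with an endpoint $a_*$. Let $\Theta(a,M,v_0)$ be superadditive in $(M,v_0)$. Suppose that along each such curve $\tilde f-\Theta$ does not decrease as $a\in J$ moves towards $a_*$. We claim that if $\tilde f\leq\Theta$ for balanced objects with $a=a_*$, then this holds for all $a\in J$.

Choose a rational $\epsilon>\delta$ which is smaller than all values of $\alpha$ over $J$. On balanced objects,
$$\Delta+\epsilon^2v_0^2=(v_1^\beta)^2-(\alpha^2-\epsilon^2)v_0^2$$
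takes non-negative values in a discrete set. Take a counterexample $E$ for which it is minimal, and move along its curve towards $a_*$. The inequality $\tilde f>\Theta$ persists, so $E$ is destabilized on the way. At that wall $E$ is an extension of two balanced objects, and by superadditivity one of them is a counterexample. Both satisfy $v_1^\beta>0$ and $v_1^\beta\geq a|v_0|$, while $0<\alpha^2-\epsilon^2<a^2$. So both have smaller $\Delta+\epsilon^2v_0^2$ than $E$. This contradiction proves the claim.

For (1), take $\Theta=a_0^3M/3$ and $a_*=a_0$. By (\ref{der}), the derivative of $\tilde f-\Theta$ is $\frac h3(a_0^3/a^3-1)$, which has the required sign on both sides of $a_0$.

For (2), first take $\Theta=\frac13\max\{0,a_1-a\}h$ for $a\geq a_*=a_0$. The derivative of $f-\Theta$ is $-\frac13(a_1-a)\frac{dh}{da}\leq0$ for $a<a_1$, and $-h/3\leq0$ for $a>a_1$. Hence $f\leq0$ for $a\geq a_1$. Then take $\Theta=\frac16(a_1^2-a^2)\sqrt\Delta$ for $a\leq a_*=a_1$. The derivative of $f-\Theta$ is $\frac13(a\sqrt\Delta-h)$, which is non-negative because $aM\geq\sqrt\Delta$.
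\end{proof}

We need only a weak form of Macr\`i's theorem \cite{Mac}. We include a proof valid in any characteristic.

\begin{lemma}\label{P3}
On $\PP^3$, with $H$ a plane and $B=0$, every balanced object satisfies $f\leq M/3$.
\end{lemma}

\begin{proof}
By Lemma \ref{prop}(1) we may assume $\alpha=1$. Choose an integer $j$ such that $e=j-\beta$ satisfies $|e|\leq\frac12$. The objects $\cO(j+2)$ and $\cO(j-2)[1]$ are $\nu_{1,\beta}$-stable \cite[Corollary 3.11]{BMS}, of positive and negative slope respectively. By Serre duality, $\Ext^i(\cO(j+2),E)=0$ for all even $i$. So Riemann--Roch gives
$$0\geq\chi(E(-j-2))=v_3^j-\frac16v_1^j=f+\frac{e^2}{2}M-\Big(\frac e3+\frac{e^3}{6}\Big)v_0.$$
Now use $|v_0|\leq M$.
\end{proof}

For a polynomial $P(z)$ of degree at most $3$, set $\langle P,E\rangle=\sum_iP^{(i)}(0)v_i(E)$, so that $\langle(z-\beta)^i/i!,E\rangle=v_i^\beta(E)$. For $E$ balanced at $(\alpha,\beta)$, put
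$$s=\beta-\alpha,\quad t=\beta+\alpha,\quad x=\frac12\Big(\frac{v_1^\beta}{\alpha}+v_0\Big),\quad y=\frac12\Big(\frac{v_1^\beta}{\alpha}-v_0\Big).$$
Checking on the basis $(z-\beta)^i$, one finds
\begin{equation}\label{pair}
\langle P,E\rangle=xP(t)-yP(s)+P'''f(E).
\end{equation}
If $\delta=0$, then $x,y\geq0$, $M=x+y$ and $h=4\alpha^2xy/(x+y)$.

\section{Tilt-stability of Frobenius pullbacks}\label{S3}

Fix $w>0$ with $wH$ very ample, and a finite morphism $\pi\colon X\to\PP^3$ with $\pi^*\cO(1)=\cO_X(wH)$. It is flat. Put $\omega_\pi=\omega_X(4wH)$. We call a number $\theta$ \emph{admissible} if $\theta>3\lambda$ and $\theta\in w\mathbb{Z}[1/p]$. Admissible numbers come arbitrarily close to $3\lambda$, and we fix one. For $n\gg0$ put
$$q=p^n,\qquad Q=q/w,\qquad c=\theta Q\in\mathbb{Z}.$$

Choose an integer $r>0$ with $rB$ integral, write $q=jr+e$ with $0\leq e<r$, and set
$$\cN=(\cO_X\oplus\omega_\pi)\otimes\big(\cO_X^{\oplus(r-e)}\oplus\cO_X(-rB)^{\oplus e}\big)\otimes\cO_X(-jrB).$$
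Only finitely many bundles $\cEnd\cN$ occur as $n$ varies. We consider the functor
$$\Phi(E)=\pi_*(\cN\otimes F^{n*}E)$$
and its left and right adjoints
$$\Psi_L(A)=F^n_*(\cN^\vee\otimes\omega_X^{1-q}\otimes\pi^*A),\qquad\Psi_R(A)=F^n_*(\cN^\vee\otimes\omega_\pi\otimes\pi^*A).$$
All three are exact on coherent sheaves. The functor $\Phi$ kills no non-zero object, and preserves both torsion and torsion free sheaves.

On $\PP^3$ we regard $\ch_i$ as a rational number and use the rescaled invariants
$$v_i(A)=\frac{\ch_i(A)}{2rw^3Q^i}.$$
All notions of Section \ref{S2} on $\PP^3$ now refer to these. Thus $\nu_{\alpha,\beta}$-stability is the usual $\nu_{Q\alpha,Q\beta}$-stability, and tensoring by $\cO(-c)$ lowers $\mu$ by $\theta$. Lemma \ref{P3} becomes
\begin{equation}\label{P3s}
f\leq\frac{x+y}{3Q^3}.
\end{equation}

\begin{lemma}\label{Chern}
There are numbers $\eta_n\to0$ such that for all $E\in\D^b(X)$,
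$$v_0(\Phi E)=v_0(E),\quad v_1(\Phi E)=v_1(E),\quad v_2(\Phi E)=v_2(E)+\eta_nv_0(E).$$
For fixed $E$ we have $v_3(\Phi E)\to v_3(E)$ as $n\to\infty$.
\end{lemma}

\begin{proof}
We have $c_1(\cN)/2r=\frac12c_1(\omega_\pi)-qB$. Hence
$$\ch(\cN)\td(X)\,\pi^*\td(\PP^3)^{-1}=2r\,e^{-qB}(1+\tau_2+\tau_3),$$
where the classes $\tau_i$ have codimension $i$ and lie in a finite set. Since $\ch_i(F^{n*}E)=q^i\ch_i(E)$, the lemma follows from Grothendieck--Riemann--Roch.
\end{proof}

\begin{lemma}\label{Hom}
The following holds for $n\gg0$. Let $A\in\D^{\leq0}(\PP^3)$ and $A'\in\D^{\geq-1}(\PP^3)$ be bounded complexes with
$$\Hom(\Psi_LA,\Psi_RA')\neq0\quad\text{and}\quad\Hom\big(\cH^0(A)(-c-1),\cH^{-1}(A')\big)=0.$$
Then $\Hom(A(-c),A')\neq0$.
\end{lemma}

\begin{proof}
For a vector bundle $V$, let $\T^l(V)$ be the degree $l$ part of the quotient of $\Sym V$ by the $p$-th powers of local sections of $V$. Differentiation identifies $\T^l(V^\vee)$ with $\T^l(V)^\vee$.

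The structure sheaf of the fibre product of $F$ with itself is locally $\cO_X[\xi_1,\xi_2,\xi_3]/(\xi_i^p)$. Filtering it by powers of the ideal of the diagonal, we obtain the canonical filtration of the functor $F^*F_*$, with factors $\T^l(\Omega_X^1)\otimes-$ for $0\leq l\leq3(p-1)$; see \cite{SunX}. By induction, $F^{n*}F^n_*$ has a filtration with factors $\cW^\vee\otimes-$, where
$$\cW=\bigotimes_{i=0}^{n-1}\T^{l_i}(F^{i*}T_X),\qquad0\leq l_i\leq3(p-1).$$
By the projection formula and duality for $\pi$, the functor $\Phi\Psi_R$ has a filtration with factors $\cT^\vee\otimes-$, where $\cT=\pi_*(\cEnd\cN\otimes\cW)$ is locally free. As $\Hom(A,\Phi\Psi_RA')\neq0$, we have $\Hom(A\otimes\cT,A')\neq0$ for one of these $\cT$.

A presentation $\cL_1\to\cL_0\to V\to0$ induces a presentation
$$\cL_1\otimes\T^{l-1}(\cL_0)\to\T^l(\cL_0)\to\T^l(V)\to0.$$
So $b(\T^l(V))\leq l\,b(V)$. Likewise $b(V\otimes V')\leq b(V)+b(V')$. Therefore
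$$b(\cW)\leq3(p-1)\sum_{i<n}b(F^{i*}T_X)=3\lambda q+o(q).$$

Choose $c_0\geq0$ such that the finitely many sheaves $\pi_*((\cEnd\cN)(iH))$, $0\leq i<w$, are $c_0$-regular in the sense of Castelnuovo and Mumford. Since $\theta>3\lambda$, we have $c\geq c_0+\lceil b(\cW)/w\rceil$ for $n\gg0$ and all $\cW$. A presentation of $\cW$ then yields an exact sequence $V_1\to V_0\to\cT\to0$ in which $V_0$ and $V_1$ are $c$-regular. The evaluation map $H^0(V_0(c))\otimes\cO(-c)\to V_0$ is surjective with $(c+1)$-regular kernel. We obtain an exact sequence of vector bundles
$$0\to\cK\to\cO(-c)^{\oplus N}\to\cT\to0,$$
where $\cK$ is an extension of two sheaves, each a quotient of a sum of copies of $\cO(-c-1)$. By the second hypothesis,
$$\Hom(A\otimes\cK[1],A')=\Hom(\cH^0(A)\otimes\cK,\cH^{-1}(A'))=0.$$
Hence $\Hom(A\otimes\cT,A')$ injects into $\Hom(A(-c),A')^{\oplus N}$.
\end{proof}

\begin{lemma}\label{slope}
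\begin{enumerate}
\item For $n\gg0$, all sheaves $G$ on $X$ and $A$ on $\PP^3$ satisfy
\begin{align*}
\mu^+(\Phi G)&\leq\mu^+(G)+\theta,&\mu^-(\Phi G)&\geq\mu^-(G)-\theta,\\
\mu^+(\Psi_RA)&\leq\mu^+(A)+\theta,&\mu^-(\Psi_LA)&\geq\mu^-(A)-\theta.
\end{align*}
\item If $G$ is torsion free and strongly semistable, then $\mu^\pm(\Phi G)\to\mu(G)$ as $n\to\infty$.
\item We have $\delta\leq3\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For the first line we may assume that $G$ is torsion free and semistable. Let $A$ be the first HN factor of $\Phi G$, let $I$ be the image of $\Psi_LA\to G$, and let $A'$ be the last HN factor of $\Phi I$. The composite $\Psi_LA\twoheadrightarrow I\to\Psi_RA'$ is non-zero. By Lemmas \ref{Hom} and \ref{Chern},
$$\mu(A)-\theta\leq\mu(A')\leq\mu(I)\leq\mu(G).$$
Next let $A'$ be the last HN factor of $\Phi G$, let $I$ be the image of $G\to\Psi_RA'$, and let $A$ be the first HN factor of $\Phi I$. The composite $\Psi_LA\to I\hookrightarrow\Psi_RA'$ is non-zero, so
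$$\mu(A')+\theta\geq\mu(A)\geq\mu(I)\geq\mu(G).$$

The second line follows by adjunction. Indeed, $\Hom(\Phi G,A)\neq0$ if $G$ is the first HN factor of $\Psi_RA$, and $\Hom(A,\Phi G)\neq0$ if $G$ is the last HN factor of $\Psi_LA$.

(2) Apply the same argument to the semistable sheaf $F^{n*}G$ and the functor $\pi_*(\cN\otimes-)$. For this functor the proof of Lemma \ref{Hom} involves only $\cW=\cO_X$, so $c$ can be replaced by $c_0$. This gives $|\mu^\pm(\Phi G)-\mu(G)|\leq c_0/Q$.

(3) Let $G$ be torsion free and semistable of slope $\beta$. By (1) and Bogomolov's inequality on $\PP^3$, each HN factor of $\Phi G$ satisfies $v_2^\beta\leq\theta^2v_0/2$. Summing and letting $n\to\infty$, we get the same inequality for $G$. Thus $\Delta(G)\geq-\theta^2v_0(G)^2$. Now let $\theta\to3\lambda$.
\end{proof}

In particular $a\geq\alpha-\theta$.

\begin{proposition}\label{stab}
Let $E$ be balanced at $(\alpha,\beta)$ with $\alpha\geq10\theta$. For $n\gg0$, the object $\Phi E$ lies in $\Coh^\beta(\PP^3)$, and its HN factors satisfy $|\nu_{\alpha,\beta}|\leq\frac54\theta$.
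\end{proposition}

\begin{proof}
Take $n$ so large that the preceding lemmas hold, $|\eta_n|\leq\theta^2/2$ and $1/Q<\alpha$. Call a non-zero object $I\in\Coh^\beta(X)$ \emph{separated} if
$$\mu^-(\cH^0(I))\geq\beta+9\theta\quad\text{and}\quad\mu^+(\cH^{-1}(I))\leq\beta-9\theta.$$
By Lemma \ref{gap}, $E$ is separated. If $I$ is separated, then $9\theta|v_0(I)|\leq v_1^\beta(I)$, and $\Phi I\in\Coh^{\beta'}(\PP^3)$ for $|\beta'-\beta|\leq\theta$ by Lemma \ref{slope}. Moreover
$$\nu_{\alpha,\beta\mp\theta}(\Phi I)=\frac{v_2^\beta(I)-\frac{\alpha^2}{2}v_0(I)\pm\theta v_1^\beta(I)+(\frac{\theta^2}{2}+\eta_n)v_0(I)}{v_1^\beta(I)\pm\theta v_0(I)}.$$
The last two terms of the numerator contribute at most $\frac{10}{9}\theta v_1^\beta(I)$ in absolute value, and the denominator is at least $\frac89v_1^\beta(I)$. If $v_1^\beta(I)=0$, all these slopes are $+\infty$. Hence
\begin{equation}\label{shift}
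\begin{split}
\nu_{\alpha,\beta}(I)\leq0\ &\Longrightarrow\ \nu_{\alpha,\beta-\theta}(\Phi I)\leq\tfrac54\theta,\\
\nu_{\alpha,\beta}(I)\geq0\ &\Longrightarrow\ \nu_{\alpha,\beta+\theta}(\Phi I)\geq-\tfrac54\theta.
\end{split}
\end{equation}

\medskip
\noindent{\bf Step 1.} {\em The upper bound.}
\medskip

Let $A$ be the first HN factor of $\Phi E$. We may assume $\nu_{\alpha,\beta}(A)\geq0$. Then $\mu^-(\cH^0(A))\geq\beta+\alpha$ by Lemma \ref{gap}, so $\mu^-(\cH^0(\Psi_LA))\geq\beta+9\theta$. In particular $\Psi_LA\in\D_\beta^{\leq0}$. Let $I\subset E$ be the image of the non-zero map $\cH^0_\beta(\Psi_LA)\to E$. Then $\nu_{\alpha,\beta}(I)\leq0$. The object $I$ is separated, because $\cH^0(I)$ is a quotient of $\cH^0(\Psi_LA)$ and $\cH^{-1}(I)\subset\cH^{-1}(E)$.

Let $A'$ be the last HN factor of $\Phi I$ for $\nu_{\alpha,\beta-\theta}$. As $\mu^+(\cH^{-1}(A'))\leq\beta-\theta$, Lemma \ref{slope} gives $\Psi_RA'\in\D_\beta^{\geq0}$. The composite
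$$\cH^0_\beta(\Psi_LA)\twoheadrightarrow I\to\cH^0_\beta(\Psi_RA')$$
is non-zero, so $\Hom(\Psi_LA,\Psi_RA')\neq0$. Also
$$\mu^-(\cH^0(A)(-c-1))\geq\beta+\alpha-\theta-1/Q>\beta-\theta.$$
So Lemma \ref{Hom} gives a non-zero map $A(-c)\to A'$. Both objects are $\nu_{\alpha,\beta-\theta}$-semistable. By (\ref{shift}),
$$\nu_{\alpha,\beta}(A)=\nu_{\alpha,\beta-\theta}(A(-c))\leq\nu_{\alpha,\beta-\theta}(A')\leq\tfrac54\theta.$$

\medskip
\noindent{\bf Step 2.} {\em The lower bound.}
\medskip

Now let $A'$ be the last HN factor of $\Phi E$. We may assume $\nu_{\alpha,\beta}(A')\leq0$. Then $\mu^+(\cH^{-1}(A'))\leq\beta-\alpha$, so $\mu^+(\cH^{-1}(\Psi_RA'))\leq\beta-9\theta$ and $\Psi_RA'\in\D_\beta^{\geq0}$. The image $I$ of $E\to\cH^0_\beta(\Psi_RA')$ is separated and satisfies $\nu_{\alpha,\beta}(I)\geq0$.

Let $A$ be the first HN factor of $\Phi I$ for $\nu_{\alpha,\beta+\theta}$. As $\mu^-(\cH^0(A))>\beta+\theta$, we have $\Psi_LA\in\D_\beta^{\leq0}$. The composite $\cH^0_\beta(\Psi_LA)\to I\hookrightarrow\cH^0_\beta(\Psi_RA')$ is non-zero, and
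$$\mu^-(\cH^0(A)(-c-1))>\beta-1/Q>\beta-\alpha.$$
Again $\Hom(A(-c),A')\neq0$ by Lemma \ref{Hom}. By (\ref{shift}), $\nu_{\alpha,\beta}(A')\geq\nu_{\alpha,\beta+\theta}(A)\geq-\frac54\theta$.
\end{proof}

\section{The proof of the main theorem}\label{S4}

We keep the notation of Section \ref{S3} and of (\ref{pair}).

\begin{proposition}\label{est}
Let $\theta$ be admissible, and let $E$ be balanced at $(\alpha,\beta)$ with $\alpha\geq10\theta$.
\begin{enumerate}
\item We have $f(E)\leq2\theta\alpha\,v_1^\beta(E)$.
\item If the torsion free HN factors of $\cH^0(E)$ are strongly semistable, then $y\geq0$ and $f(E)\leq6\theta\alpha^2y$.
\item If the HN factors of $\cH^{-1}(E)$ are strongly semistable, then $x\geq0$ and $f(E)\leq6\theta\alpha^2x$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_i$ be the HN factors of $\Phi E$, with slopes $\nu_i$. By Proposition \ref{Wall}(2), each $A_i$ is balanced at some point. So (\ref{pair}) applies to it, with weights $x_i,y_i\geq0$ and
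$$s_i=\beta+\nu_i-\sqrt{\alpha^2+\nu_i^2},\qquad t_i=\beta+\nu_i+\sqrt{\alpha^2+\nu_i^2}.$$
Put $\varepsilon=2\theta\leq\alpha/5$. Proposition \ref{stab} gives $|s_i-s|\leq\varepsilon$ and $|t_i-t|\leq\varepsilon$. Both $s_i-s$ and $t_i-t$ have the sign of $\nu_i$. Define
$$\Sigma(P)=\sum_i\big(x_iP(t_i)-y_iP(s_i)\big).$$
Since $\Sigma(z-\beta)=v_1^\beta(E)=\alpha(x+y)$, we have
\begin{equation}\label{mass}
\sum_i(x_i+y_i)\leq\tfrac54(x+y).
\end{equation}
Below, $o(1)$ refers to $n\to\infty$ with $E$ fixed. By Lemma \ref{Chern}, (\ref{pair}), (\ref{P3s}) and (\ref{mass}),
\begin{align}
\Sigma(P)&=xP(t)-yP(s)+o(1)&&\text{if }\deg P\leq2,\label{quad}\\
6f(E)&\leq\Sigma(P)+o(1)&&\text{if $P$ is a monic cubic with }P(s)=P(t)=0.\label{cubic}
\end{align}

(1) Take $P=(z-s)(z-\beta)(z-t)$. At each $s_i$ and $t_i$,
$$|P|\leq\varepsilon(\alpha+\varepsilon)(2\alpha+\varepsilon)\leq6\theta\alpha^2.$$
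The claim follows from (\ref{mass}) and (\ref{cubic}).

(2) By Lemma \ref{gap}, $\mu^-(\cH^0(E))\geq t$. Hence $2\alpha y=v_1^t(E)\geq0$, and $\mu^-(\cH^0(\Phi E))\geq t-o(1)$ by Lemma \ref{slope}(2). Put
$$S_+=\sum_{\nu_i\geq0}x_i(t_i-t),\qquad S_-=\sum_{\nu_i<0}x_i(t-t_i),\qquad W=\sum_iy_i(t-s_i).$$
All terms in these sums are non-negative.

Let $A'$ be the quotient of $\Phi E$ whose HN factors are the $A_i$ with $\nu_i<0$. Then $\mu^-(\cH^0(A'))\geq t-o(1)$ and $\mu^+(\cH^{-1}(A'))\leq\beta$. Since $v_0(A')$ is bounded by (\ref{mass}), it follows that $\langle z-t,A'\rangle\geq-o(1)$. Thus
$$S_-\leq W+o(1).$$
For $P=z-t$, (\ref{quad}) reads $S_+-S_-+W=2\alpha y+o(1)$. Therefore
$$S:=S_++S_-\leq2\alpha y+W+o(1).$$
For $P=(z-t)^2$, (\ref{quad}) gives
$$(2\alpha-\varepsilon)W\leq\sum_iy_i(t-s_i)^2\leq4\alpha^2y+\varepsilon S+o(1).$$
Combining the last two inequalities, we get
$$(2\alpha-2\varepsilon)W\leq2\alpha y(2\alpha+\varepsilon)+o(1).$$
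Hence $W\leq3\alpha y+o(1)$ and $S\leq5\alpha y+o(1)$. Finally, (\ref{cubic}) for $P=(z-s)(z-t)^2$ gives
$$6f(E)\leq\varepsilon(2\alpha+\varepsilon)(S+W)+o(1)\leq36\theta\alpha^2y+o(1).$$

(3) Now $2\alpha x=v_1^s(E)\geq0$ and $\mu^+(\cH^{-1}(\Phi E))\leq s+o(1)$. Put
$$S_+=\sum_{\nu_i\leq0}y_i(s-s_i),\qquad S_-=\sum_{\nu_i>0}y_i(s_i-s),\qquad W=\sum_ix_i(t_i-s).$$
The subobject $A\subset\Phi E$ whose factors are the $A_i$ with $\nu_i>0$ satisfies $\langle z-s,A\rangle\geq-o(1)$. So again $S_-\leq W+o(1)$. The polynomials $z-s$, $(z-s)^2$ and $(z-t)(z-s)^2$ give the same inequalities as in (2), with $x$ in place of $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The bound $\delta\leq3\lambda$ is Lemma \ref{slope}(3). Let $\theta$ be admissible, and let $a_0$ be the value of $a$ at $\alpha=10\theta$. Then $99\theta^2\leq a_0^2\leq100\theta^2$.

(1) At $\alpha=10\theta$, Proposition \ref{est}(1) gives
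$$\tilde f\leq f\leq20\theta^2v_1^\beta\leq a_0^3M/3.$$
By Lemma \ref{prop}(1), all balanced objects satisfy $\tilde f\leq\frac{1000\theta^3}{3a}v_1^\beta$. Let $\theta\to3\lambda$.

(2) All semistable sheaves are strongly semistable, and $\delta=0$. At $\alpha=10\theta$, parts (2) and (3) of Proposition \ref{est} give
$$f\leq6\theta\alpha^2\min\{x,y\}\leq12\theta\alpha^2\frac{xy}{x+y}=3\theta h.$$
Lemma \ref{prop}(2) applies with $a_1=19\theta$. Let $\theta\to3\lambda$.
\end{proof}

\section{The proofs of Corollary \ref{Reider} and Theorem \ref{lambda}}\label{S5}

In this section $B=0$ and $d=H^3$.

\subsection{Proof of Corollary \ref{Reider}}
We study the extension used in \cite{BBMT} and \cite[Section 5]{Sun}. Inequality (\ref{BMT}) is not available to us. Instead we show that Proposition \ref{est}(2) and (3) apply to the destabilizing factors.

Choose an admissible $\theta$ with $m\geq100\theta$. Let $\ell<m/8$ be the length of $Z$, and put $\beta=m/2$. By Serre duality, we must show that every $\xi\in\Ext^2(I_Z(mH),\cO_X)$ is zero. The class $\xi$ defines an exact sequence in $\Coh^\beta(X)$,
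$$0\to\cO_X[1]\to E\to I_Z(mH)\to0,$$
with $v^\beta(E)=(0,md,0,\frac{m^3d}{24}-\ell)$. Thus $\nu_{\alpha,\beta}(E)=0$ for all $\alpha$, and
\begin{equation}\label{fE}
f(E)=\frac{md}{6}\Big(\frac{m^2}{4}-\alpha^2\Big)-\ell.
\end{equation}

\medskip
\noindent{\bf Step 1.} {\em $E$ is semistable for $\alpha=m/2$.}
\medskip

Here $a>\alpha/2$. Both $I_Z(mH)$ and $\cO_X[1]$ have slope zero and $v_1^\beta=\alpha d$. It suffices to show that they are semistable.

Suppose that $I_Z(mH)$ is not. Its first HN factor $G$ is a sheaf of positive rank with $\nu_{\alpha,\beta}(G)>0$. Lemma \ref{gap} gives $ad\rk G\leq\alpha d$, so $\rk G=1$. The kernel of the map of sheaves $G\to I_Z(mH)$ is the sheaf $\cH^{-1}$ of the quotient. It is torsion free of rank zero, hence zero. The last part of Lemma \ref{gap} now gives $\mu(G)\geq m$. So $G$ is a subsheaf of $I_Z(mH)$ with the same $v_0$ and $v_1$. Then $\nu_{\alpha,\beta}(G)\leq0$, a contradiction.

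The last HN factor of $\cO_X[1]$ is $G[1]$ for a torsion free sheaf $G$, and it has slope at most zero. As before, Lemma \ref{gap} gives $\rk G=1$ and then $\mu(G)\leq0$. So the non-zero map $\cO_X\to G$ is an isomorphism, and $\cO_X[1]$ is semistable.

\medskip
\noindent{\bf Step 2.} {\em $E$ is destabilized by objects of rank $\pm1$.}
\medskip

If $E$ were semistable for $\alpha=2m/5$, then Proposition \ref{est}(1) and (\ref{fE}) would give $\ell\geq\frac{7}{1000}m^3d$. This forces $\ell\geq1$, hence $m>8$, and then it contradicts $\ell<m/8$.

So there are $\rho\in(2m/5,m/2]$ and an exact sequence
$$0\to E'\to E\to E''\to0$$
of objects balanced at $(\rho,\beta)$, such that $\nu_{\alpha,\beta}(E')>0$ for $\alpha<\rho$. In particular $\rk E'=-\rk E''>0$. At $\alpha=\rho$ we have $a>m/3$. By (\ref{rank}), the ranks of the four cohomology sheaves of $E'$ and $E''$ add up to less than $3$. Therefore $E'$ is a sheaf of rank one, $\cH^{-1}(E'')$ has rank one, and $\cH^0(E'')$ is torsion.

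\medskip
\noindent{\bf Step 3.} {\em $\rho=m/2$ and $\xi=0$.}
\medskip

Put $N=d(m^2/4-\rho^2)\geq0$. The equation $\nu_{\rho,\beta}(E')=0$ reads
$$N=mH^2\ch_1(E')-2H\ch_2(E'),$$
so $N$ is an integer. Proposition \ref{est}(2) applies to $E'$, and Proposition \ref{est}(3) applies to $E''$. Since
$$y(E')+x(E'')=x(E)-d=\frac d\rho\Big(\frac m2-\rho\Big),$$
we obtain, at $\alpha=\rho$,
$$\frac{mN}{6}-\ell=f(E')+f(E'')\leq6\theta\rho d\Big(\frac m2-\rho\Big)\leq3\theta N.$$
Hence $\ell\geq(\frac16-\frac{3}{100})mN\geq mN/8$, and so $N=0$.

It follows that $\rho=m/2$ and $y(E')=0$. So $E'$ has the same $v_0,v_1,v_2$ as $\cO_X(mH)$. By Lemma \ref{gap}, $\mu^-(E')\geq m$, so the torsion subsheaf of $E'$ has dimension at most one. It vanishes because $E'$ is semistable of finite slope. The composite $E'\to E\to I_Z(mH)$ has torsion cokernel $T=\cH^0(E'')$. Hence it is injective, and $T$ has finite length. The class $\xi$ restricts to zero on $E'$, so it comes from $\Ext^2(T,\cO_X)=0$. \qed

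\subsection{Proof of Theorem \ref{lambda}}
(1) By \cite[Theorem 2.1]{MR}, the $F^{n*}T_X$ are semistable bundles of rank three with $c_1\sim_{num}0$ and $Hc_2=0$. Such bundles form a bounded family \cite[Theorem 4.4]{Lan1}. So they are all $j$-regular in the embedding given by $wH$, for one $j\geq0$. Thus $b(F^{n*}T_X)\leq(j+1)w$ for all $n$, and $\lambda=0$.

(2) Let $g$ be the least positive integer such that $L=gH$ is very ample and $L-K_X$ is globally generated. We first show that
\begin{equation}\label{20g}
\lambda\leq b(T_X)\leq20g.
\end{equation}
The sheaves $\Omega_X^i((i+1)L)$ are globally generated, since this is true on projective space. Hence so are $\omega_X(4L)$ and $T_X(4L)=\Omega_X^2(3L)\otimes\cO_X(L-K_X)$. Let $R$ be the kernel of a surjection $\cO_X^{\oplus N}\to T_X(4L)$ with $N>3$. Then $R^\vee$ is globally generated, and so is
$$R(12L-K_X)\cong\textstyle\bigwedge^{N-4}R^\vee.$$
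Therefore $R(16L)$ is globally generated, which proves (\ref{20g}).

It remains to show that $g\leq\max\{5\kappa,5\cdot10^{11}\}$. Suppose not, and put $m=6001g>300\lambda$ and $j=10^5$. Then
$$\binom{j+3}{3}<2\cdot10^{14}<\frac m8.$$
By Corollary \ref{Reider}, $K_X+mH$ is very ample and separates $j$-jets at every point. So its Seshadri constants are at least $j$. As $\kappa H-K_X$ is nef, the Seshadri constants of $H$ are at least $j/(m+\kappa)>16/g$.

For $i=1,2$, the divisor $L_i=(g-1)H-iK_X$ is the sum of $(g-1-2\kappa)H$ and a nef class, and $g-1-2\kappa>g/2$. So $L_i$ is ample with Seshadri constants greater than $8$. By \cite[Corollary 3.2]{MuS}, the adjoint of an ample divisor on a smooth threefold is very ample once all its Seshadri constants exceed $6$. Hence $(g-1)H$ and $(g-1)H-K_X$ are very ample. This contradicts the minimality of $g$. \qed

\section{The proof of Theorem \ref{sharp}}\label{S6}

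\subsection{Optimality of the correction}
Since $0\leq3\gamma<\delta^2$, there is a torsion free semistable sheaf $G$ with $\Delta(G)<-3\gamma v_0(G)^2$. Let $\mu$ be its slope. The function $\Delta/v_0=-2v_2^\mu$ is additive on sheaves of slope $\mu$. After passing to a Jordan--H\"older factor, we may therefore assume that $G$ is stable.

By Proposition \ref{Wall}(4) and (2), for all large $\alpha$ the sheaf $G$ is balanced at $(\alpha,\beta)$, where $\beta=\mu-u$ and $u=\sqrt{\alpha^2+\Delta/v_0^2}$. Then
$$\frac{v_3^\beta}{v_1^\beta}=\frac{v_3^\mu+uv_2^\mu+u^3v_0/6}{uv_0}=\frac{\alpha^2}{6}-\frac{\Delta}{3v_0^2}+O(\alpha^{-1}).$$
This proves Theorem \ref{sharp}(1).

\subsection{A threefold with vanishing Chern classes}
Let $p=2$. As in Hirokado's construction \cite{Hir}, we take a quotient by a foliation. We use the configuration of $\mathbb{F}_4$-points of the plane, which also underlies the K3 surface of \cite{DK}.

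In homogeneous coordinates $x,y,z$, consider
$$\vartheta=x^4\partial_x+y^4\partial_y+z^4\partial_z\in H^0(\PP^2,T_{\PP^2}(3)).$$
On the chart $z=1$ it is the vector field
$$\vartheta_0=(x^4+x)\partial_x+(y^4+y)\partial_y,$$
which satisfies $\vartheta_0^2=\vartheta_0$. The zeros of $\vartheta$ are the $21$ points of $\PP^2(\mathbb{F}_4)$. At each of them its linear part is the Euler vector field.

Let $S$ be the blow-up of the five zeros on the line $z=0$, and put $L=-K_S$. Then $L^2=4$ and $c_2(S)=8$. The lift of $\vartheta$ vanishes along each exceptional curve, and after division by the equation of that curve it has no zero there. So $\vartheta$ gives a section of $T_S(L)$ which vanishes only at the other $16$ points. The cubic $z^3$ gives a section of $\cO_S(L)$ which vanishes at none of these $16$ points.

Let $C$ be an ordinary elliptic curve, with a non-zero invariant vector field $\partial$ such that $\partial^2=\partial$. Put $Y=S\times C$, and write $L$ also for its pullback to $Y$. The section $(\vartheta,z^3\partial)$ of $T_Y(L)$ vanishes nowhere, so it defines a subbundle
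$$\mathcal{F}\cong\cO_Y(-L)\subset T_Y.$$
Generically $\mathcal{F}$ is spanned by $\vartheta_0+\partial$, which equals its own square. Thus $\mathcal{F}$ is a smooth $p$-closed foliation. By \cite{Eke}, the quotient $\varphi\colon Y\to X$ is finite flat of degree two, $X$ is a smooth projective threefold, and there is an exact sequence
$$0\to\mathcal{F}\to T_Y\to\varphi^*T_X\to\mathcal{F}^{\otimes2}\to0.$$
Hence, up to numerical equivalence,
$$\varphi^*c(T_X)=(1+L+c_2(S))\,\frac{1-2L}{1-L}=1+c_2(S)-2L^2=1.$$
So all Chern classes of $X$ are numerically trivial.

Consider the rank two bundle $V=\varphi_*\cO_Y$. The ideal of the diagonal in $Y\times_XY$ has square zero and is isomorphic to $\mathcal{F}^\vee$. This gives an exact sequence
$$0\to\cO_Y(L)\to\varphi^*V\to\cO_Y\to0.$$
Thus $\varphi^*c_1(V)=L$ and $\varphi^*(\ch_1^2-4\ch_2)(V)=-L^2$.

The bundle $V$ is stable for every polarization. Indeed, a line bundle $V'\subset V$ has a non-zero map $\varphi^*V'\to\cO_Y$ by adjunction, so its degree is at most zero. On the other hand $V$ has positive degree, because $L$ is effective and non-zero.

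Twist $V$ by a line bundle to get a bundle $G$ for which $H=c_1(G)$ is ample. With this polarization and $B=0$,
$$\Delta(G)=H^3\cdot H(\ch_1^2-4\ch_2)(G)=-\tfrac12H^3\,(\varphi^*H\cdot L^2).$$
This is negative, since $L^2$ is numerically four times a fibre of $Y\to S$. Hence $\delta>0$, and Theorem \ref{sharp}(1) with $\gamma=0$ completes the proof. \qed

\end{document}
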